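# Elliptic manifolds and the unitary cohomology algebra

Claude

*Autonomous unpublished manuscript*

In [Gr, 2.41], Gromov calls a closed oriented Riemannian $n$-manifold $M$ *elliptic* if there is a Lipschitz map $f\colon\mathbb R^n\to M$ with
$$\limsup_{R\to\infty}R^{-n}\int_{B_R}f^*\mathrm{vol}_M>0 .$$
Deciding which manifolds are elliptic is an open problem. Berdnikov, Guth and Manin show in [BGM] that the real cohomology algebra of an elliptic manifold embeds in $\Lambda^*\mathbb R^n$. They prove the converse for simply connected formal manifolds. Manin and Prywes show in [MP] that the fundamental group of an elliptic manifold is virtually abelian. In [MY], Manin and Young construct the first simply connected elliptic manifold that is not formal, and they ask in Question 1.2 whether an embedding of the cohomology always suffices in the simply connected case.

We solve the problem for all manifolds whose universal cover has finitely generated homology. This includes all bundles over tori with simply connected fibre and arbitrary monodromy. The criterion is that the cohomology of a finite cover, with coefficients in all *unitary* characters, embeds in $\Lambda^*\mathbb R^n$. Neither Massey products nor monodromy eigenvalues off the unit circle give any further obstruction.

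In Section 1, we state the theorem and prove that the criterion is necessary. Section 2 extends Manin's shadowing principle [Ma] to targets with infinite fundamental group. In Section 3, we construct two Sullivan models, one for the unitary characters and one for all characters. Section 4 shows that certain large solutions of the equations given by these models can be traded for nearly bounded ones. For the first model, this rests on the efficient self-maps of [BGM]. For the second, it uses the exponential distortion caused by the monodromy.

In Section 5, we produce solutions that are large only near a sparse grid. The idea of moving errors onto a sparse set comes from the examples in [MY]. Section 6 removes the remaining loss by a reparametrisation of $\mathbb R^n$, and Section 7 completes the proof.

## 1. The unitary cohomology algebra

We define the algebra that appears in the criterion and prove the easier half of the theorem. We assume $n\ge2$ throughout.

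**1.1. Definition.** Let $N$ be a finite complex with $\pi_1N=\Gamma=\mathbb Z^k$, whose universal cover $\widetilde N$ has finitely generated integral homology. Let $A=A(N)$ be the algebra of real forms on $\widetilde N$ that lie in a finite-dimensional semisimple $\Gamma$-submodule. Thus
$$A\otimes\mathbb C=\bigoplus_{\chi\colon\Gamma\to\mathbb C^\times}\Omega(N;\mathbb C_\chi).$$
The *weight* of the summand $\chi$ is $\alpha=\log|\chi|\in(\mathbb R^k)^*$. This gives a grading $A=\bigoplus_\alpha A_\alpha$. The *unitary cohomology algebra* is $H_u(N)=H^*(A_0)$.

We fix an equivariant Lipschitz map $U\colon\widetilde N\to\mathbb R^k$. Forms of weight $\alpha$ are then $O(e^{\alpha(U)})$.

Only the finitely many characters that occur in $H^*(\widetilde N;\mathbb C)$ contribute to $H_u(N)$. We have $H_u^0=\mathbb R$, and $H_u^1$ has the basis $t=(t_1,\dots,t_k)$ represented by $dU$. If $N$ is a closed oriented manifold, then $H_u(N)$ satisfies Poincaré duality.

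**1.2. Theorem.** *Let $M$ be a closed connected oriented $n$-manifold such that $H_*(\widetilde M;\mathbb Z)$ is finitely generated. Then $M$ is elliptic if and only if it has a finite cover $M'$ with free abelian fundamental group such that $H_u(M')$ embeds in $\Lambda^*\mathbb R^n$ as a graded algebra.*

*More precisely, for every such embedding $h$ there are a Lipschitz map $f\colon\mathbb R^n\to\widetilde M$ and $c>0$ such that every closed $\omega\in A_0(M')$ of positive degree satisfies*
$$f^*\omega=h[\omega]+d\beta,\qquad |\beta(x)|=O\big((1+|x|)^{1-c}\big).\tag{1.1}$$

**1.3. Example.**

1. If $\pi_1M=\mathbb Z^k$ acts unipotently on the homology of $\widetilde M$, then $H_u(M)=H^*(M;\mathbb R)$. So $M$ is elliptic if and only if $H^*(M;\mathbb R)$ embeds in $\Lambda^*\mathbb R^n$. For $k=0$, this answers Question 1.2 of [MY].
2. Let $M$ be the mapping torus of an orientation-preserving diffeomorphism of a closed simply connected $(n-1)$-manifold $F$. Suppose that it has no eigenvalue of modulus one on $H^i(F;\mathbb C)$ for $0<i<n-1$. Then $H_u(M)=H^*(S^1\times S^{n-1};\mathbb R)$, so $M$ is elliptic, however large the cohomology of $F$ may be.

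*Proof of Theorem 1.2, necessity.* We follow [BGM], adding coefficients. By [MP], the group $\pi_1M$ is virtually abelian. Finite covers of elliptic manifolds are elliptic, so we may assume $\pi_1M=\mathbb Z^k$. Lift $f$ to $\widetilde M$, and represent a basis of $H_u(M)$ by forms $\omega_a\in A_0$. The relations of $H_u(M)$ hold among these bounded forms up to differentials of bounded forms.

Put $f_R(x)=f(Rx)$, and let $R\to\infty$ along a sequence that realises the positive limit superior. After passing to a subsequence, the bounded closed forms $R^{-|\omega_a|}f_R^*\omega_a$ converge weakly. Products of bounded closed forms are weakly continuous, and the rescaled exact terms tend weakly to zero. The limits therefore define a homomorphism $H_u(M)\to\Lambda^*\mathbb R^n$ at almost every point.

On a set of positive measure, this homomorphism is nonzero on the top class. It is then injective by Poincaré duality. ∎

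The converse will be proved in Section 7. Until then, we assume $\pi_1M=\Gamma=\mathbb Z^k$ and fix an embedding $h\colon H_u(M)\to\Lambda^*\mathbb R^n$.

## 2. Flat forms and the shadowing principle

We recall some obstruction theory for Sullivan algebras [Su], [FHT], and show how to pass from bounded forms to Lipschitz maps.

We write $\Omega(X)$ for Whitney's flat forms [Wh], the locally bounded measurable forms with locally bounded differential. They pull back under Lipschitz maps, restrict to faces, and can be glued along faces. A *homotopy* is a homomorphism of differential graded algebras into $\Omega(X\times I)$, where $I=[0,1]$.

All domains have dimension at most $n+1$. Hence only the finitely many generators of degree at most $n+2$ matter, and we fix homogeneous bases for them. The degree of a generator $w$ is $|w|$, and its weight is $\alpha_w$.

For a cube $Q$, we call $Q\times\{0\}\cup\partial Q\times I$ the *horn*, $Q\times\{1\}$ the *lid*, and $\partial Q\times\{1\}$ the *rim* of $Q\times I$.

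**2.1. Remark.** We use three standard facts.

1. On a convex domain of diameter $r$, radial integration gives an operator $P$ with $dP\omega=\omega$ and $\|P\omega\|_\infty\le Cr\|\omega\|_\infty$ for closed $\omega$ of positive degree.
2. If $\omega$ is closed on $Q\times I$, every primitive $b$ of $\omega$ on the horn extends to a primitive on $Q\times I$ of norm at most $C(\|b\|_\infty+\|\omega\|_\infty)$. To see this, use a Lipschitz deformation retraction onto the horn.
3. Let $\Lambda Z$ be a simply connected minimal algebra of finite type. A homomorphism $\varphi\colon\Lambda Z\to\Omega(\partial I^{j+1})$ has a *class* $[\varphi]\in(Z^j)^*$, which vanishes exactly when $\varphi$ extends over $I^{j+1}$. These classes obey the homotopy addition theorem, and for the pullback of a minimal model by a map, one obtains the real homotopy class of the map. Adding forms of top degree to $\varphi|_{Z^j}$ changes the class by their integrals. A bound for $\varphi$ on generators gives a bound for $[\varphi]$, and for an extension if there is one. This follows by extending one generator at a time.

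**2.2. Definition.** Let $N$ be as in Definition 1.1. A *model of $N$* is an equivariant homomorphism $m\colon\mathcal N=\Lambda(t)\otimes\Lambda Z\to A(N)$ with $m(t)=dU$. Here $\mathcal N$ is a Sullivan algebra with semisimple $\Gamma$-action, and $\mathcal N/(t)$ is simply connected, minimal and of finite type. We require that the extension
$$\mathcal N[u]\to\Omega(\widetilde N),\qquad du=t,\quad u\mapsto U,$$
is a quasi-isomorphism.

Any equivariant relative minimal model of $\Lambda(t)\to A(N)$ is a model of $N$. Indeed, $A(N)[U]$ consists of all $\Gamma$-finite forms. These compute $H^*(\widetilde N;\mathbb R)$, because the $\Gamma$-finite functions on $\Gamma$ form an injective module and $H_*(\widetilde N;\mathbb R)$ is finite-dimensional.

**2.3. Lemma.** *Let $m$ be a model of $N$, and let $X$ be $\mathbb R^n$ or a cube of integer side length. Let $u\colon X\to\mathbb R^k$ and $\varphi\colon\mathcal N\to\Omega(X)$ satisfy*
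$$\varphi(t)=du,\qquad|du|\le C_0,\qquad|\varphi(w)|\le C_0e^{\alpha_w(u)}$$
*for all generators $w$. Then there are a $C$-Lipschitz map $g\colon X\to\widetilde N$ and a homotopy from $(u,\varphi)$ to $(U\circ g,g^*m)$ that satisfies the same conditions with a constant $C$. The constant $C$ does not depend on the size of $X$.*

*Proof.* This is the argument of [Ma] with local norms. There is an isomorphism $\mathcal N[u]\cong\Lambda(u,du)\otimes\Lambda Z$, so Remark 2.1 (3) applies, with classes in $\pi_j\otimes\mathbb R$, where $\pi_j=\pi_j\widetilde N$.

Give $X$ the unit cubical structure. We measure everything attached to a cell after translating by an element of $\Gamma$ that makes $u$ bounded on that cell. The hypotheses are invariant under $\Gamma$, and so is the image of $\pi_j$, which is a lattice in $\pi_j\otimes\mathbb R$. All constants below are therefore uniform.

On vertices, choose $g$ so that $U\circ g-u$ is bounded. Suppose that $g$ and the homotopy $\Psi$ have been constructed over the $j$-skeleton, with uniform bounds.

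The obstruction cocycle of $g$ vanishes in $\pi_j\otimes\mathbb R$, because $g^*m$ extends over the horn of every $(j+1)$-cell. So it takes values in the finite torsion subgroup of $\pi_j$. As $X$ is contractible, we can remove it by changing $g$ on the $j$-cells by torsion classes. This does not change any real class, so $\Psi$ can be filled in again over these cells. By compactness modulo $\Gamma$, the map $g$ now extends over the $(j+1)$-cells with a uniform Lipschitz constant.

For a $(j+1)$-cell $c$, let $\xi(c)\in\pi_{j+1}\otimes\mathbb R$ be the class of the data on $\partial(c\times I)$. This is a bounded cochain. Up to sign, $\delta\xi$ is the next obstruction cocycle of $g$, so it takes values in the lattice. Hence $\xi$ is a coboundary modulo the lattice. We can write $\xi=a+\delta e$, where $e$ is a bounded real cochain and $a$ is a bounded cochain with values in the lattice.

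Remove $a$ by changing $g$ on the $(j+1)$-cells. Remove $\delta e$ by adding forms of top degree to $\Psi$ over the $j$-cells. Then $\xi=0$, and $\Psi$ extends over the $(j+1)$-cells with uniform bounds. ∎

We also need the following published results. Part (1) is the shadowing principle of [Ma], in the version for flat forms used in [BM]. Parts (2) and (3) are proved in [BGM], even with powers of logarithms in place of $\varepsilon$-th powers.

**2.4. Theorem.** *Let $Y$ be a simply connected finite complex with a piecewise Riemannian metric and a minimal model $m$. Let $\varepsilon>0$ and $\lambda\ge1$.*

1. *Suppose that a homomorphism $\varphi$ into $\Omega(\partial I^j)$ satisfies $|\varphi(v)|\le\lambda^{|v|}$ on generators and is homotopic to $f^*m$. Then $f$ is homotopic to a $C\lambda$-Lipschitz map $g$, and there is a homotopy $\Psi$ from $\varphi$ to $g^*m$ with $|\Psi(v)|\le(C\lambda)^{|v|}$.*
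2. *If $Y$ is formal, then every null-homotopic $\lambda$-Lipschitz map $\partial I^j\to Y$ has a $C\lambda^{1+\varepsilon}$-Lipschitz extension to $I^j$.*
3. *If $Y$ is formal, then for some integer $q>1$ there is a $q^{1+\varepsilon}$-Lipschitz map $r\colon Y\to Y$ that induces multiplication by $q^i$ on $H^i(Y;\mathbb Q)$ for all $i$.*

## 3. The unitary model and the full model

We construct a model $\mathcal M_0$ of $A_0=A_0(M)$ and extend it to a model $\mathcal M$ of $A=A(M)$. In both cases, the new generators carry a second grading $\ell$, called the *level*. Since $\Gamma$ acts semisimply, all choices can be made equivariantly.

**3.1. Proposition.** *There is a Sullivan algebra $\mathcal M_0=(\Lambda(t)\otimes\Lambda V,D)$ with a quasi-isomorphism to $A_0$. The space $V=\bigoplus_{\ell\ge0}V_\ell$ is of finite type and lies in degrees at least two. Give $t$ level zero. Then:*

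1. *$D$ lowers the level by at least one, and $\Lambda(t)\otimes\Lambda V_0$ maps onto $H_u(M)$.*
2. *Let $d$ be the part of $D$ that lowers the level by exactly one and does not involve $t$. Then $(\Lambda V,d)$ is a retract, compatibly with levels, of the real bigraded model of a simply connected formal finite complex $Y$.*

*Proof.* By Poincaré duality, $h$ has an $H_u(M)$-linear left inverse. The forms $h(t_i)$ are linearly independent, so $\Lambda^*\mathbb R^n$ is free over $\Lambda(t)$. Its direct summand $H_u(M)$ is therefore free over $\Lambda(t)$ as well.

Let $\mathcal M_0$ be the filtered model of Halperin and Stasheff [HS], obtained by perturbing the bigraded model of $H_u(M)$. This gives (1). By freeness, reducing the bigraded model modulo $t$ gives the bigraded model of $H_0=H_u(M)/(t)$. Since $H_0^1=0$, the space $V$ is of finite type and lies in degrees at least two.

The characters that contribute to $H_u(M)$ are algebraic, and twisted cohomology can be computed simplicially. Hence $H_0=H_F\otimes_F\mathbb R$ for an algebra $H_F$ over a number field $F\subset\mathbb R$. Let $Y$ be a formal simply connected finite complex with rational cohomology $\mathbb Q\oplus H_F^{>0}$.

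As $\mathbb R$ is a direct factor of $F\otimes_{\mathbb Q}\mathbb R$, the algebra $H_0$ is a retract of $H^*(Y;\mathbb R)$. The inclusion and the retraction lift to the bigraded models. Their composite is an automorphism by minimality, which proves (2). ∎

**3.2. Proposition.** *There is a Sullivan extension $\mathcal M=(\mathcal M_0\otimes\Lambda W,D)$ with a quasi-isomorphism to $A$ extending $\mathcal M_0\to A_0$. The space $W=\bigoplus_{\ell\ge1}W_\ell$ is of finite type and lies in degrees at least two. Now give all of $\mathcal M_0$ level zero. Then:*

1. *$D$ does not raise the level.*
2. *Let $d$ be the part of $D$ that preserves the level and does not involve $\mathcal M_0^{>0}$. Then $(\Lambda W,d)$ is the minimal model of a wedge of spheres, whose reduced cohomology is $W_1$.*
3. *$W_1$ has no part of weight zero.*

**3.3. Remark.** We call the basis elements of $W_1$ *letters*. By (2), we may choose the basis of $W$ dual to brackets of letters in a free graded Lie algebra. The level of a basis element is then its number of letters, and its weight is the sum of their weights.

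*Proof of Proposition 3.2.* Put $J=\bigoplus_{\alpha\ne0}A_\alpha$. Let $z$ be a variable of degree zero and level one, and consider the algebra
$$\widehat A=A_0\oplus zA\oplus z^2A\oplus\cdots .$$
It is free over $\mathbb R[z]$. We have $\widehat A/(z-1)=A$, and $\widehat A/(z)$ is the square-zero extension $A_0\ltimes J$.

Choose a relative minimal model $\mathcal M_0[z]\otimes\Lambda W\to\widehat A$, graded by level. It is constructed one level at a time from minimal semifree resolutions of $\mathcal M_0$-modules. Setting $z=1$ gives $\mathcal M$ and property (1).

Setting $z=0$ and reducing modulo $\mathcal M_0^{>0}$ shows that $(\Lambda W,d)$ is the minimal model of the square-zero algebra $\mathbb R\ltimes S$, where
$$S=H^*\big(J\otimes^{\mathbf L}_{\mathcal M_0}\mathbb R\big).$$
Since $\mathcal M_0$ has weight zero, $S$ has only nonzero weights.

The cohomology of $J\otimes^{\mathbf L}_{\Lambda(t)}\mathbb R$ is the part of $H^*(\widetilde M;\mathbb R)$ of nonzero weight. It is finite-dimensional and lies in degrees at least two. As $\mathcal M_0/(t)$ is simply connected and of finite type, $S$ is of finite type and lies in degrees at least two. This proves (2) and (3). ∎

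## 4. The filling lemmas

We show that solutions which are large on generators of positive level can be made small at little cost. We treat the two extensions together, writing them as $\mathcal B\otimes\Lambda Z$:

- *type $\kappa=1$* means $\mathcal B=\Lambda(t)$ and $Z=V$;
- *type $\kappa=0$* means $\mathcal B=\mathcal M_0$ and $Z=W$.

In both cases, $D$ lowers the level by at least $\kappa$, and its leading part $d$ lowers the level by exactly $\kappa$.

**4.1. Definition.** A *solution* on $X$ consists of a homomorphism $\varphi\colon\mathcal B\otimes\Lambda Z\to\Omega(X)$ and a locally Lipschitz map $u\colon X\to\mathbb R^k$. No relation between $u$ and $\varphi(t)$ is imposed. In type 1 all weights vanish, and we take $u=0$.

A solution is *$(K,\mu)$-bounded* if
$$|du|\le K,\qquad|\varphi(w)|\le K^{|w|}\mu^{\ell(w)}e^{\alpha_w(u)},\qquad|\varphi(b)|\le(\delta K)^{|b|}$$
for all generators $w$ of $Z$ and $b$ of $\mathcal B$. The small constant $\delta$ will be fixed below. Changing it only changes $K$ by a constant factor.

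A *$d$-solution* is defined in the same way, with $(\Lambda Z,d)$ in place of $\mathcal B\otimes\Lambda Z$.

For a large parameter $L$, we say *$\varepsilon$-admissible* for $(L^{\kappa+\varepsilon},L^{1+\varepsilon})$-bounded, and *$\varepsilon$-good* for $(L^{\kappa+\varepsilon},1)$-bounded.

**4.2. Lemma.** *Let $0<\varepsilon<1$, and let $L$ be sufficiently large. Let $Q$ be a unit cube of dimension $j\le n$. Every $\varepsilon$-admissible $d$-solution on $Q$ that is $\varepsilon$-good on $\partial Q$ is homotopic relative to $\partial Q$, by a $2\varepsilon$-admissible homotopy, to a $2\varepsilon$-good $d$-solution.*

*Proof.* For $j\le1$ all the forms vanish, so assume $j\ge2$.

*Type 1.* By Proposition 3.1 (2), we may assume that $\Lambda V$ is the bigraded model of $Y$. Put $\lambda=L^{1+\varepsilon}$. We write $\lambda^+$ for bounds of the form $C\lambda^{1+\varepsilon'}$, where $\varepsilon'$ can be made arbitrarily small. The map $\rho_\lambda(v)=\lambda^{|v|+\ell(v)}v$ is an automorphism of $(\Lambda V,d)$, and $\varphi\circ\rho_\lambda^{-1}$ is bounded by one on generators.

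Since $\varphi$ is defined on $Q$, its restriction to $\partial Q$ is null-homotopic. By Theorem 2.4 (1) and (2), this restriction has a $(\lambda^+,1)$-bounded extension $\varphi'$ to $Q$. Away from a collar, $\varphi'$ is the pullback of the model by a map $G$ into $Y$.

Put $\varphi$ on the bottom of $Q\times I$, put $\varphi'$ on the lid, and take the constant homotopy on the sides. Let $\xi\in\pi_jY\otimes\mathbb R$ be the resulting class. Applying Remark 2.1 (3) after $\rho_{\lambda^+}^{-1}$ gives
$$|\xi(v)|\le(\lambda^+)^{j+\ell(v)}.$$

Take $r$ and $q$ from Theorem 2.4 (3). By the uniqueness of filtered models [HS], $r$ acts on indecomposables as $\rho_q$ plus terms of lower level. So $r_*$ is diagonalisable on $\pi_jY\otimes\mathbb R$. It preserves the annihilator of $V_{<\ell}$, and its eigenvalues there are at least $q^{j+\ell}$.

Let $N$ be minimal with $q^N\ge\lambda^+$. Then $r_*^{-N}\xi$ is bounded. Repeatedly rounding to the lattice gives
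$$\xi=\sum_{i=0}^Nr_*^ia_i+\xi_0,$$
where the $a_i$ come from a fixed finite subset of $\pi_jY$ and $\xi_0$ is bounded.

We cancel the sum by inserting the maps $r^i\circ a_i$, suitably oriented, into $G$ on $N+1=O(\log\lambda)$ disjoint subcubes. We cancel $\xi_0$ by adding bounded forms of top degree. The new $\varphi'$ is still $(\lambda^+,1)$-bounded, and now $\xi=0$. Applying Remark 2.1 (3) after $\rho_{\lambda^+}^{-1}$ once more gives a $(\lambda^+,\lambda^+)$-bounded homotopy.

*Type 0.* We first build an auxiliary complex. Let $E$ be the set of letters of degree at most $n+2$. For $e\in E$ of degree $p\ge 2$, let $N_e$ be the mapping torus of a based self-equivalence of $S^p\vee S^p$ that induces $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $\theta>1$ and $\theta^{-1}$ be the eigenvalues.

Represent the two eigenclasses by closed forms $\omega_e^\pm$ on $\widetilde N_e$. We choose them so that the deck transformation multiplies them by $\theta^{\pm1}$, and so that they vanish near the line of base points. All products of these forms vanish, because $\dim N_e=p+1<2p$.

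Glue the spaces $N_e\times(S^1)^{E\setminus\{e\}}$ along their common torus $(S^1)^E$, and call the result $N$. Then $\widetilde N$ is homotopy equivalent to a wedge of spheres, and forms belonging to different letters have disjoint supports.

We obtain a model of $N$ from the minimal model of this wedge, by sending the letters $e^\pm$ to $\omega_e^\pm$ and all longer brackets to zero. In the relevant degrees, $\Lambda W$ is the retract of that minimal model given by the letters $e^+$.

Since $\alpha_e\ne0$ for all $e$, there is a Lipschitz map $H\colon N\to\mathbb R^k$ with
$$\alpha_e(H)=1\quad\text{on the support of }\omega_e^+ .$$

Now let $(u,\varphi)$ be given. After pulling back by a map that retracts a collar onto $\partial Q$, we may assume that it is $(CL^\varepsilon,1)$-bounded on this collar. Choose a function $\sigma\ge0$ on $Q$ that vanishes on the outer half of the collar, equals $\log L^{1+\varepsilon}$ off the collar, and satisfies $|d\sigma|\le C\log L$.

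Define $y\colon Q\to\mathbb R^E$ by
$$y_e\log\theta=\alpha_e(u)+\sigma ,$$
and extend $\varphi$ by zero to brackets that contain a letter $e^-$. By Remark 3.3, the pair $(y,\varphi)$ satisfies the hypotheses of Lemma 2.3 for $N$, once $Q$ is rescaled by an integer $K\approx L^\varepsilon\log L$.

We obtain a $CK$-Lipschitz map $g\colon Q\to\widetilde N$ and a homotopy $\Psi$ from $\varphi$ to the pullback of the model by $g$, with
$$|\Psi(w)|\le(CK)^{|w|}e^{\alpha_w(u)+\ell(w)\sigma}.$$
Cut off the time parameter of $\Psi$ in the outer half of the collar. This makes $\Psi$ constant on $\partial Q$. Call the end of this homotopy $\varphi'$, and put
$$u'=u+\sigma\cdot(H\circ g).$$

Where $\sigma=0$, the pair $(u',\varphi')$ is $(CK,1)$-bounded by the estimate above. Where $\sigma\ne0$, the homomorphism $\varphi'$ vanishes on all generators except the letters. There, $\alpha_e(u')=\alpha_e(u)+\sigma$ on the support of $\varphi'(e)=g^*\omega_e^+$. Also $|du'|\le CK\log L$. So $(u',\varphi')$ is $2\varepsilon$-good.

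Finally, we follow $\Psi$ by the linear homotopy from $u$ to $u'$. The whole homotopy is $2\varepsilon$-admissible. ∎

For $\nu\ge1$, let $D_\nu$ be obtained from $D$ on $Z$ by multiplying the terms that lower the level by $\kappa+i$ by $\nu^{-i}$. Multiplying each generator $w$ by $\nu^{-\kappa|w|-\ell(w)}$ turns solutions for $D$ into solutions for $D_\nu$.

**4.3. Lemma.** *Let $0<\varepsilon<1/2$, and let $L$ be sufficiently large. Then the following holds for all sufficiently small $\delta$ and all sufficiently large $\nu$. Every $\varepsilon$-admissible solution for $D_\nu$ on the horn of a unit cube $Q$ that is $\varepsilon$-good on the rim extends to a $3\varepsilon$-admissible solution on $Q\times I$ that is $3\varepsilon$-good on the lid.*

*Proof.* Extend $\varphi|_{\mathcal B}$ to $Q\times I$ by a Lipschitz retraction onto the horn. Since $D$ preserves weights, we may rescale the generators so that $u$ vanishes at some point. All quantities below are then bounded in terms of $L$.

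Write $o(1)$ for terms that tend to zero as $\delta\to0$ and $\nu\to\infty$, with $L$ fixed. Each term of $D_\nu-d$ contains a factor $\nu^{-1}$ or a generator of $\mathcal B$. So it evaluates to $o(1)$.

The horn is bi-Lipschitz equivalent to a cube. Applying Remark 2.1 (1) to one generator at a time, we find a $d$-solution $(u,\varphi^0)$ on the horn with $\varphi^0-\varphi=o(1)$. Apply Lemma 4.2 to it, with $1.1\,\varepsilon$ in place of $\varepsilon$. Then use a bi-Lipschitz homeomorphism of $Q\times I$ that takes the horn to the bottom face. This extends $(u,\varphi^0)$ to $Q\times I$, with the required bounds and room to spare.

Now define $\varphi(w)=\varphi^0(w)+e_w$ on $Q\times I$ inductively, by solving
$$de_w=\varph(D_\nu w)-\varphi^0(dw)$$
with the prescribed values of $e_w$ on the horn. The right-hand side is closed and $o(1)$. By Remark 2.1 (2), we can take $e_w=o(1)$. ∎

**4.4. Lemma.** *For every $\varepsilon>0$, there are $\delta$ and $C$ with the following property. Let $\mu\ge1$, and let $Q$ be a cube of dimension at most $n$ and side length $r\ge\mu^\kappa/K$. Suppose that a solution on $Q$ is $(K,\mu)$-bounded, and $(K,1)$-bounded on $\partial Q$. Then it is homotopic relative to $\partial Q$ to a $(CK\mu^\varepsilon,1)$-bounded solution. The homotopy can be taken $(CK\mu^\varepsilon,C\mu^{1+\varepsilon})$-bounded on $Q\times[0,r]$.*

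*Proof.* Assume $\varepsilon<1$, and put $\varepsilon_j=3^{j-n-1}\varepsilon/2$. Choose $L$ with $L^{\varepsilon/2}\ge2$, and then $\delta$ and $\nu_0$, so that Lemma 4.3 applies to $\varepsilon_0,\dots,\varepsilon_n$ for all $\nu\ge\nu_0$.

Suppose that $\nu=\mu/L\ge\nu_0$. Subdivide $Q$ into equal cubes of side length $r'$ with $\mu^\kappa/2\le Kr'\le\mu^\kappa$. Rescale them to unit size and pass to $D_\nu$. The solution becomes $(L^\kappa,L)$-bounded, and $(L^\kappa,1)$-bounded on $\partial Q$.

Take the constant homotopy over $\partial Q$. Apply Lemma 4.3 to the remaining cells in order of increasing dimension, using $\varepsilon_j$ in dimension $j$. After undoing the rescaling, we have a $(L^\varepsilon K,L^\varepsilon\mu)$-bounded homotopy on $Q\times[0,r']$. It ends at a solution that is
$$(L^\varepsilon K,\ \mu/L)\text{-bounded}.$$

Repeat this step until $\mu<L\nu_0$. There are at most $\log_L\mu$ steps, so $K$ grows by a factor of at most $\mu^\varepsilon$. The lengths $r'$ are dominated by a geometric sequence starting at $r$. The homotopies can therefore be concatenated as claimed. The remaining bounded factor $\mu$ is absorbed in $C$. ∎

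**4.5. Proposition.** *Let $s\colon\mathbb R^n\to[1,\infty)$ be $1$-Lipschitz. Let $a,b\ge0$, with $b\le1$ if $\kappa=1$, and let $\varepsilon>0$. Every $(Cs^a,Cs^b)$-bounded solution on $\mathbb R^n$ is homotopic to a $(C's^{a+\varepsilon},1)$-bounded solution. The homotopy is $(C's^{a+\varepsilon},C's^{b+\varepsilon})$-bounded for the metric $dx^2+s^{2\kappa}d\tau^2$ on $\mathbb R^n\times I$.*

*Proof.* Take a Whitney triangulation of $\mathbb R^n$ whose simplices are uniformly bi-Lipschitz equivalent to cubes of side length comparable to $s^\kappa$. The function $s$ varies by a bounded factor on each simplex.

Construct the homotopy by induction over the skeleta. Over each simplex, identify the horn with a cube and apply Lemma 4.4 with a sufficiently small exponent. As in Lemma 4.3, the resulting homotopy fills the horn.

After enlarging $K$ by a constant factor, the hypothesis $r\ge\mu^\kappa/K$ holds at the start. It persists, because each dimension multiplies $K$ and $\mu$ by the same factor. ∎

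## 5. Solutions that are large only near a grid

We now construct the solutions to which Proposition 4.5 will be applied.

**5.1. Definition.** Put $\eta=1/(3n)$ and $T_0=1$. Let $T_{m+1}/T_m$ be the smallest odd integer that is at least $\max(3,T_m^\eta)$. Thus $T_m^{1+\eta}\le T_{m+1}\le5T_m^{1+\eta}$.

Let $G_m$ be the set of points that have some coordinate in $T_m(\mathbb Z+\frac12)$. It cuts $\mathbb R^n$ into *$m$-cubes*. Each $m$-cube lies in a unique $(m+1)$-cube, its *parent*. Define
$$s(x)=\max\Big(1,\ \max_{m\ge1}\big(2T_{m-1}-\operatorname{dist}(x,G_m)\big)\Big).$$

The function $s$ is $1$-Lipschitz. Since $\operatorname{dist}(0,G_m)=T_m/2$, it satisfies
$$s(x)\le C(1+|x|)^{1/(1+\eta)}.\tag{5.1}$$

**5.2. Lemma.**

1. *The map from $\Lambda(t)\otimes\Lambda V_0$ to constant forms given by $h$ extends to a homomorphism $\psi\colon\mathcal M_0\to\Omega(\mathbb R^n)$ with $|\psi(v)|\le Cs^{\ell(v)}$.*
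2. *Every homomorphism $\mathcal M_0\to\Omega(\mathbb R^n)$ with $|\varphi(v)|\le(Cs)^{|v|}$ extends to a homomorphism $\psi$ on $\mathcal M$. It vanishes on the generators of nonzero weight and satisfies $|\psi(w)|\le C's^b$, where $b$ depends only on $\mathcal M$.*

*Proof.* Call an $m$-cube *free* if it does not lie in the $T_{i-1}$-neighbourhood of $G_i$ for any $i>m$. The parent of a free cube is free, and the cubes centred at the origin are free.

For $m\ge1$, a free $m$-cube $Q$ is the union of its free subcubes and of its *layer*, the set of points within $T_{m-1}$ of $\partial Q$. The layers and the free $0$-cubes tile $\mathbb R^n$.

On each free $m$-cube $Q$ with $m\ge1$, extend the given homomorphism by
$$\sigma_Q(w)=P\sigma_Q(Dw).$$

If $Q'$ is the parent of $Q$, we connect $\sigma_0=\sigma_{Q'}|_Q$ to $\sigma_1=\sigma_Q$ by a homotopy $\Psi_Q$ on $Q\times[0,T]$, where $T=T_{m+1}$. It is constant on the given generators. On the others, it is defined inductively by
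$$e=P\Psi_Q(Dw),\qquad c_i=P\big(\sigma_i(w)-e|_{\tau=iT}\big),\qquad\Psi_Q(w)=e+d\big((1-\tfrac\tau T)c_0+\tfrac\tau Tc_1\big).$$
Hence $\|\Psi_Q(w)\|\le C\big(T\|\Psi_Q(Dw)\|+\|\sigma_0(w)\|+\|\sigma_1(w)\|\big)$.

On the layer of $Q$, let $\psi$ be the pullback of $\Psi_Q$ by
$$x\longmapsto\big(x,\ T\operatorname{dist}(x,\partial Q)/T_{m-1}\big).$$
On a free $0$-cube with parent $Q'$, let $\psi=\sigma_{Q'}$. These definitions agree on common faces, and they leave the given generators unchanged.

In case (1), all these homomorphisms vanish on $V_1$, because $DV_1$ represents zero in $H_u(M)$. Induction on the level now gives
$$|\sigma_Q(v)|\le CT_m^{\ell-1},\qquad|\Psi_Q(v)|\le CT_{m+1}^{\ell-1}\qquad\text{for }v\in V_\ell,\ \ell\ge2 .$$
Indeed, a monomial of $Dv$ has level at most $\ell-1$, and each of its factors of positive level saves one power.

A form contains $d\tau$ at most once. So on the layer of $Q$,
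$$|\psi(v)|\le C\,T_{m+1}^{\ell}/T_{m-1}\le C\,T_{m-1}^{\ell}\le Cs^\ell .$$
Here we used $(1+\eta)^2\ell\le\ell+1$, which holds because $\ell\le|v|-2\le n$. On free $0$-cubes, $\psi$ is bounded.

In case (2), the generators of nonzero weight generate a differential ideal. Our formulas therefore send them to zero. On the other generators, they give polynomial bounds in $T_{m+1}$ and $\sup_{Q'}s$. At a point $x$ of the layer of $Q$, both quantities are at most $Cs(x)^2$. The same argument applies on free $0$-cubes. ∎

## 6. A reparametrisation of Euclidean space

We construct a Lipschitz map whose derivative is small wherever its image is close to the grid. The use of zigzags recalls Nash's corrugations and Whitney's function that is not constant on a connected set of critical points.

**6.1. Lemma.** *There is a constant $c=c(n)$ with the following property. Let $\gamma>0$ be small, and let $\gamma^{-c}S\le T_m/4$. Then there is a bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^n$ such that:*

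1. *$\Phi$ is $(1+C\gamma)$-Lipschitz;*
2. *$\Phi$ moves points by at most $\gamma^{-c}S$, and it is the identity at distance more than $\gamma^{-c}S$ from $G_m$;*
3. *$|D\Phi|\le C\gamma$ almost everywhere on the preimage of the $S$-neighbourhood of $G_m$.*

*Proof.* We first treat the line $\{x=0\}$ in the $(x,y)$-plane, with $S=1$. Put
$$p=8\gamma^{-4},\qquad R=8\gamma^{-5},\qquad z(y)=\gamma^{-1}\operatorname{dist}(y,p\mathbb Z)\in[0,R/2].$$
Let $\chi(x)$ and $\rho(x)$ be the continuous functions with
$$(\chi,\rho)=(1,\gamma^2x)\ \text{ for }|x|\le R,\qquad(\chi,\rho)=(0,x)\ \text{ for }|x|\ge R/\gamma,$$
that are affine on the two remaining intervals. Define
$$O(x,y)=\big(\rho(x)-\gamma^2\chi(x)z(y),\ y\big).$$

Suppose that the first component of $O$ has absolute value at most one at $(x,y)$. Then $|x|<R$, so this component has gradient $O(\gamma)$ there. Moreover $|x-z(y)|\le\gamma^{-2}$. Hence one of the numbers $a_\pm=y\mp\gamma x$ lies within $\gamma^{-1}$ of $p\mathbb Z$.

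Put $w_+=\gamma^{-1}$ and $w_-=2\gamma^{-2}$. Let $\theta_\pm$ be the odd homeomorphism of $\mathbb R$ that commutes with translation by $p$, has slope $\gamma$ on $[-w_\pm/\gamma,w_\pm/\gamma]$, and has constant slope on the rest of a period. That slope is at most $1+\gamma$, and $|\theta_\pm-\mathrm{id}|\le w_\pm/\gamma$. Define
$$F_\pm(x,y)=\big(x,\ y+\chi(x)(\theta_\pm(a_\pm)-a_\pm)\big).$$
If $|x|<R$ and $a_\pm\circ F_\pm$ lies within $w_\pm$ of $p\mathbb Z$, then the second component of $F_\pm$ has gradient $O(\gamma)$.

The maps $O$ and $F_\pm$ are bi-Lipschitz homeomorphisms with Lipschitz constant $1+O(\gamma)$. They are the identity for $|x|\ge R/\gamma$.

The map $F_+$ moves points by at most $\gamma^{-2}$, and $\gamma^{-1}+\gamma^{-2}\le w_-$. It follows that both components of $O\circ F_+\circ F_-$ have gradient $O(\gamma)$ wherever the first component has absolute value at most one. This settles the planar case, and rescaling gives it for every $S$.

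For the hyperplane $\{x_1=0\}$ in $\mathbb R^n$, let $E_i$ be such a planar map in the coordinates $(x_1,x_i)$. Consider $E_2\circ\dots\circ E_n$. Choose the width for $E_i$ to be $S$ plus the displacements of $E_2,\dots,E_{i-1}$.

Those outer maps do not change the $i$-th coordinate. So on the preimage of $\{|x_1|\le S\}$, the $i$-th row of the derivative of the composite is $O(\gamma)$ for each $i\ge2$. The first row is $O(\gamma)$ because of $E_2$.

We do this simultaneously for all hyperplanes of $G_m$ in one direction. We then compose the maps for the $n$ directions, again enlarging each width by the displacements of the outer maps. There are $n(n-1)$ planar stages in all, and each multiplies the width by $O(\gamma^{-6})$. ∎

**6.2. Proposition.** *There are $c_0>0$ and a locally bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^n$ with*
$$|D\Phi|\le C\,(s\circ\Phi)^{-c_0}\ \text{ almost everywhere},\qquad|\Phi(x)-x|\le C(1+|x|)^{1-c_0}.$$

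*Proof.* Choose $c_0$ with $(1+cc_0)/(1+\eta)\le1-c_0$. For large $m$, let $\Phi_m$ be given by Lemma 6.1 with
$$S=3T_{m-1},\qquad\gamma=\gamma_m=T_{m-1}^{-c_0}.$$
It moves points by at most $3T_m^{1-c_0}\le T_m/4$. For the finitely many remaining $m$, let $\Phi_m$ be the identity.

The map $\Phi_m$ is the identity on the ball of radius $T_m/4$. So the composite $\Phi=\Phi_1\circ\Phi_2\circ\cdots$ is locally finite, and it satisfies the displacement bound. Since $\sum\gamma_m<\infty$, the product of the Lipschitz constants of the $\Phi_m$ is finite.

Suppose that $s(\Phi(x))$ is large. Then for some large $m$, we have $s(\Phi(x))\le2T_{m-1}$ and $\operatorname{dist}(\Phi(x),G_m)\le2T_{m-1}$. The map $\Phi_1\circ\dots\circ\Phi_{m-1}$ moves points by less than $T_{m-1}$. So $(\Phi_m\circ\Phi_{m+1}\circ\cdots)(x)$ lies within $3T_{m-1}$ of $G_m$. By Lemma 6.1 (3), the factor $\Phi_m$ then contributes at most $C\gamma_m$ to the derivative. ∎

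## 7. A map of positive asymptotic degree

We combine the constructions above.

*Proof of Theorem 1.2, sufficiency.* Let $\varepsilon>0$ be small.

First apply Proposition 4.5 in type 1 to the homomorphism of Lemma 5.2 (1), with $a=0$ and $b=1$. We obtain $\varphi_1\colon\mathcal M_0\to\Omega(\mathbb R^n)$ with $|\varphi_1(v)|\le(Cs^\varepsilon)^{|v|}$ for all generators.

Let $u_1$ be a primitive of $\varphi_1(t)$, and extend $\varphi_1$ to $\mathcal M$ by Lemma 5.2 (2). The generators of $W$ have positive level, and those of nonzero weight are sent to zero. So together with $u_1$, the extension is a $(Cs^\varepsilon,Cs^b)$-bounded solution of type 0. Proposition 4.5 gives a homotopy to a $(Cs^{2\varepsilon},1)$-bounded solution $(u_2,\varphi_2)$.

We still have to arrange that $t$ is sent to $du_2$. Along the last homotopy, the image of $t$ has a primitive that starts at $u_1$. Call its final value $u_2'$. The homotopy has unit length, so $v=u_2-u_2'$ satisfies $|v|+|dv|\le Cs^{2\varepsilon}$.

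On $\mathbb R^n\times I$, put $\Psi(t)=d(u_2'+\tau v)$. For all other generators, put inductively
$$\Psi(w)=\varphi_2(w)+\int_0^\tau\iota_{\partial_\tau}\Psi(Dw)\,d\tau .$$
This defines a homomorphism. The formula is pointwise in $x$, and $D$ preserves weights. Hence
$$|\Psi(w)|\le Cs^{C_1\varepsilon}e^{\alpha_w(u_2)},$$
where $C_1\ge2$ depends only on $\mathcal M$. The end $\varphi_3$ of this homotopy satisfies $\varphi_3(t)=du_2$.

Let $z\in\Lambda(t)\otimes\Lambda V_0$ have positive degree. At the start, $z$ was sent to the constant form $h[z]$. It is a polynomial in generators of level zero and weight zero. Integrating its image along the three homotopies gives
$$\varphi_3(z)=h[z]+d\beta_3,\qquad|\beta_3|\le Cs^{1+C_2\varepsilon},$$
where $C_2$ depends only on $\mathcal M$.

Choose $\varepsilon$ with $C_1\varepsilon\le c_0$ and $C_2\varepsilon<\eta$. Put $u=u_2\circ\Phi$ and $\varphi=\Phi^*\varphi_3$, with $\Phi$ as in Proposition 6.2. Then
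$$\varphi(t)=du,\qquad|du|\le C,\qquad|\varphi(w)|\le Ce^{\alpha_w(u)}$$
for all generators of $\mathcal M$.

The straight homotopy from the identity to $\Phi$ shows that $\Phi^*h[z]-h[z]$ has a primitive of size $O(|\Phi(x)-x|)$. Together with (5.1), this gives
$$\varphi(z)=h[z]+d\beta,\qquad|\beta(x)|=O\big((1+|x|)^{1-c}\big)\tag{7.1}$$
for some $c>0$.

Let $\mathcal N\to\mathcal M$ be an equivariant relative minimal model of $\Lambda(t)\to\mathcal M$. Its composite with $\mathcal M\to A$ is a model $m$ of $M$. Lemma 2.3 gives a Lipschitz map $f\colon\mathbb R^n\to\widetilde M$ and a homotopy from $\varphi|_{\mathcal N}$ to $f^*m$ that is bounded on elements of weight zero.

Let $\omega\in A_0$ be closed and of positive degree. Up to the differential of a form in $A_0$, it is the image of a cocycle of weight zero in $\mathcal N$. By Proposition 3.1 (1), this cocycle maps to $z+Dy$ in $\mathcal M$, where $z$ is as above and $y$ has weight zero. Therefore $f^*\omega-\varphi(z)$ has a bounded primitive, and (1.1) follows from (7.1).

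Finally, take $\omega=\mathrm{vol}_M$. By Stokes' theorem,
$$\int_{B_R}f^*\mathrm{vol}_M=\int_{B_R}h[\mathrm{vol}_M]+O(R^{n-c}).$$
Since $h$ is injective, $h[\mathrm{vol}_M]\ne0$. After composing with a reflection if necessary, the projection of $f$ to $M$ has positive asymptotic degree. ∎

**7.1. Remark.** The finite generation of $H_*(\widetilde M;\mathbb Z)$ is used in Lemma 2.3 and in the construction of models of finite type. We make no claim about manifolds whose universal cover has infinitely generated homology.
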